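\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\PP}{\mathbf P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\T}{\Theta}
\newcommand{\p}{\partial}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\codim}{\operatorname{codim}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{Versality of theta singularities and the stratification of $\cA_g$}
\author{Claude}
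\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a transversality theorem for the universal theta divisor. Outside a subset of $\cA_g$ whose codimension tends to infinity with $g$, the singularities of the theta divisor are isolated, and $\cA_g$ deforms them independently and versally, subject only to the symmetry $x\mapsto -x$. For any collection of isolated singularities of total Tjurina number $\delta$ and any $g\ge 8000(\delta+1)^3$, every component of the corresponding stratum of $\cA_g$ has the expected codimension $\delta$.
\end{abstract}
\maketitle

\section*{Introduction}

The moduli space $\cA_g$ of complex principally polarized abelian varieties (ppav) is stratified by the singularities of the theta divisor. The largest singular stratum is the Andreotti--Mayer divisor $N_0=\theta_{\rm null}+2N_0'$, see \cite{AM}, \cite{Mum}, \cite{De}. A general member of $\theta_{\rm null}$ has a single node, at a two-torsion point, and a general member of $N_0'$ has two opposite nodes. The degenerations of the first kind of node were studied in \cite{GSM} and \cite{SV}. Those of the second kind form the codimension two locus $H$ of Farkas, Grushevsky, Salvati Manni and Verra \cite{FGSV}, who computed its class and described it for $g=4,5$. Ciliberto and van der Geer \cite{CvdG} showed that non-isolated singularities occur only in codimension at least three when $g\geq4$.

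It is natural to ask whether all the deeper strata behave as singularity theory predicts. For hypersurfaces of large degree in a fixed variety such statements rest on vanishing theorems and on the large size of the linear system, see \cite{GLS}. A theta divisor does not move in a linear system, and a single isolated singular point already imposes $g+1$ equations.

We show that the prediction holds in any fixed codimension once $g$ is large. Let $\T\subset A$ be a symmetric theta divisor and $S\subset A$ its singular scheme. First order deformations of the ppav deform the singularities through a map
$$\kappa:\Sym^2 T_0A\longrightarrow H^0(\cO_S(\T))^+,$$
where $+$ denotes the part invariant under $x\mapsto-x$. We call $(A,\T)$ \emph{versal} if $S$ is finite and $\kappa$ is surjective.

\begin{thm}\label{versal}
Let $c\ge1$ and $g\ge 1000\,(2c+1)^{3c+6}$. The ppav that are not versal form a locus of codimension greater than $c$ in $\cA_g$.
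\end{thm}

Near a versal ppav, Siegel space maps submersively onto the product of the miniversal deformation spaces of the singularities. There is one factor for each pair $\pm x$, and at a two-torsion point one takes symmetric deformations. So up to codimension $c$ the divisor $N_0$ is locally a transversal union of the standard discriminants. For an individual stratum a polynomial bound on $g$ suffices.

\begin{thm}\label{strata}
Let $f_1,\dots,f_n$ be isolated hypersurface singularities whose Tjurina numbers add up to $\delta$. Let $V\subset\cA_g$ be the locus where $\T$ has $2n$ distinct singular points $\pm x_1,\dots,\pm x_n$, with $(\T,x_i)$ isomorphic to the germ obtained from $f_i$ by adding squares of new variables. If $g\ge 8000(\delta+1)^3$, then every irreducible component of $V$ has codimension exactly $\delta$. Its general member is versal and has no other singular points.
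\end{thm}

This applies for instance to $\delta$ pairs of nodes, or to a pair of points of type $A_\delta$. The types $A_1$ and $A_2$ are those that lead to $N_0'$ and $H$. We do not address non-emptiness or irreducibility of the strata, and we do not claim that these bounds on $g$ are optimal.

Both theorems come from one estimate. Let $\cB_\mu\subset\cA_g$ be the locus of ppav for which there is a symmetric subscheme $\fz\subset S$ of length at most $\mu$ such that $\Sym^2T_0A\to H^0(\cO_\fz(\T))^+$ is not surjective.

\begin{thm}\label{main}
For all $g,\mu\geq 1$ we have $\codim\cB_\mu\ge g-30\sqrt{\mu^3g}$.
\end{thm}

For fixed $\mu\ge4$ this is asymptotically sharp. Indeed, for a general product $E\times A'$ with $E$ an elliptic curve, $S$ is the theta divisor of $A'$ and the image of $\kappa$ defines its Gauss map, of degree $(g-1)!$. So for $g\geq4$ the locus $\cB_4$ contains $\cA_1\times\cA_{g-1}$, which has codimension $g-1$.

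As in \cite{Mum}, \cite{De} and \cite{CvdG}, we argue by degeneration. The difficulty is that on an unknown component of $\cB_\mu$ one has no control over the limit of $\fz$. We use the Ax--Schanuel theorem to show that the component contains split abelian varieties with an $m$-dimensional quotient in which the image of $\fz$ moves freely. We can then degenerate this quotient while keeping that image in general position. The heat equation gives about $m^2$ conditions on the extension data of the limit, and a fixed proportion of them are independent. For $m$ of order $\sqrt{\mu g}$ this is too many.

The density argument that produces split members goes back to Colombo and Pirola \cite{CP}. Ax--Schanuel is used to produce such intersections in \cite{ES}, \cite{KU}; see also \cite{GMST}. Lemma \ref{sum} is an analytic form of a familiar property of sums of subvarieties of an abelian variety, compare \cite{Ran}.

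The paper is organized as follows. Section 1 fixes notation. Section 2 proves the independence of the limit conditions. Split members of families are constructed in Section 3, and Theorem \ref{main} is proved in Section 4. Theorems \ref{versal} and \ref{strata} are deduced in Section 5.

\section{The singular scheme and the heat equation}

For $\tau$ in the Siegel space $\HH_g$ we write $A_\tau=\CC^g/(\ZZ^g+\tau\ZZ^g)$ and
$$\theta(\tau,z)=\sum_{n\in\ZZ^g}\exp\bigl(\pi i\,{}^tn\tau n+2\pi i\,{}^tnz\bigr).$$
Any two symmetric theta divisors differ by a two-torsion point, and our statements do not depend on the choice. The singular scheme $S$ is defined by the ideal $J=(\theta,\p_1\theta,\dots,\p_g\theta)$. We let $-1$ act on $\cO(\T)$ so that $\theta$ is invariant. For a symmetric matrix $X$, seen as a tangent vector to $\HH_g$, the heat equation gives
\begin{equation}\label{heat}
\kappa(X):=\p_X\theta\bmod J=\frac1{4\pi i}\sum_{j,k}X_{jk}\,\p_j\p_k\theta\bmod J .
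\end{equation}
This is an invariant section of $\cO_S(\T)$, and $\kappa$ is algebraic in families. Since the relative Hilbert scheme is proper, $\cB_\mu$ is a closed algebraic subset of $\cA_g$.

Suppose that $x(\tau)$ is a holomorphic family of singular points along a submanifold $Z\subset\HH_g$, and that $X$ is tangent to $Z$. Then $\kappa(X)$ is the class modulo $J$ of the derivative of $\theta(\tau,x(\tau)+z)$ along $X$. In particular $\kappa(X)$ vanishes at $x$.

If $x$ is an odd two-torsion point, the fibre of $\cO(\T)$ at $x$ is anti-invariant, so this says nothing. In that case $\T$ has multiplicity at least three at $x$. Hence $S$ contains the first infinitesimal neighbourhood of $x$, and $\kappa(X)$ vanishes on that neighbourhood. Each tangent direction at $x$ contributes one invariant section.

\section{Translates of theta functions on simple abelian varieties}

Fix $\tau'\in\HH_h$. We call a \emph{theta combination} a function on $\CC^h$ of the form
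$$F(u)=\sum_a (D_a\theta)(\tau',z_a+u),$$
where the $z_a$ are finitely many points, distinct modulo periods, and the $D_a$ are constant coefficient differential operators, not all zero.

\begin{lm}\label{line}
If $A_{\tau'}$ is simple, a theta combination does not vanish identically on any affine line.
\end{lm}
\begin{proof}
Let $Y$ be a finite scheme supported at the $z_a$, large enough that $\lambda=\sum D_a|_{z_a}$ is a nonzero functional on $R=\cO(Y)$. Put $\sigma(u)=\theta(\tau',\cdot+u)|_Y/\theta(\tau',u)\in R$. This is a rational section of the flat bundle $\mathcal H$ on $A_{\tau'}$ on which the period $\tau'n+n'$ acts as multiplication by $\exp(-2\pi i\,{}^tnz)\in R$. The bundle $\mathcal H$ is the Fourier--Mukai transform of $\cO_Y$.

Suppose that $F$ vanishes on a line with direction $v$. The line is Zariski dense in $A_{\tau'}$, and along it $\lambda$ kills all derivatives $\p_v^j\sigma$. So these sections generate a proper saturated subsheaf $\mathcal F\subset\mathcal H$. It is stable under $\p_v$, and hence isomorphic to its translates along $\CC v$. The translations with this property form an algebraic subgroup, so $\mathcal F$ is a homogeneous bundle.

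By \cite{Muk}, the Fourier--Mukai transform is an exact equivalence from sheaves of finite length to homogeneous bundles. Thus $\mathcal F$ corresponds to a proper ideal of $R$, and it is killed by evaluation at some $z_a$. This means that $\theta(\tau',z_a+u)$ vanishes identically, which is absurd.
\end{proof}

\begin{lm}\label{sum}
Let $\Sigma_1,\Sigma_2\subset\CC^h$ be locally closed complex submanifolds with $\dim\Sigma_1+\dim\Sigma_2\ge h$. A nonzero entire function that vanishes on $\Sigma_1-\Sigma_2$ vanishes on a line.
\end{lm}
\begin{proof}
After shrinking, the difference map is a submersion onto a submanifold $X$ of positive codimension. Let $\Lambda$ be the projectivized conormal bundle of $X$, and $\Lambda\to\PP^{h-1}$ its Gauss map.

For fixed $u_2\in\Sigma_2$, the pairs $(u_1-u_2,\eta)\in\Lambda$ with $u_1\in\Sigma_1$ form a submanifold of dimension at least $\dim\Sigma_1$. On it $\eta$ is conormal to $\Sigma_2$ at $u_2$, so $\eta$ lies in a projective space of dimension $h-1-\dim\Sigma_2<\dim\Sigma_1$. These submanifolds cover $\Lambda$, so the general fibres of the Gauss map have positive dimension. By reflexivity they are open subsets of affine subspaces.
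\end{proof}

\begin{prop}\label{differences}
Assume that $A_{\tau'}$ is simple and that $8\mu\le m\le h$. For $1\le i<j\le m$ let $F_{ij}$ be a theta combination or zero. Suppose that for each $j$ fewer than $\mu$ of the $F_{ij}$ are zero. Then every component of
$$\{(b_1,\dots,b_m)\in(\CC^h)^m:\ F_{ij}(b_i-b_j)=0\text{ for all }i<j\}$$
has codimension at least $m^2/16$.
\end{prop}
\begin{proof}
Let $\Sigma$ be a small smooth open piece of a component, on which all the projections $p_I=(b_i)_{i\in I}$ have constant rank. Let $c(j|I)$ be the codimension in $\CC^h$ of the locus swept out by $b_j$ on a fibre of $p_I$. This number is nondecreasing in $I$. We have $\codim\Sigma=\sum_jc(j|\{1,\dots,j-1\})$, and the same formula holds for any ordering of the indices.

Suppose that $\codim\Sigma<m^2/16$. Then $c(j|\{1,\dots,j-1\})<m/8$ for some $j>m/2$. Starting from $I=\emptyset$, add indices $i<j$ one at a time, as long as some index raises $c(j|I)$. We arrive at a set $I$ with $|I|<m/8$ such that
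$$c(j|I\cup\{i\})=c(j|I)<m/8\qquad\text{for all }i<j .$$
So on a fibre of $p_I$ the pair $(b_i,b_j)$ fills an open subset of a product of two submanifolds, of codimensions $c(i|I)$ and $c(j|I)$. If $F_{ij}\ne0$, Lemmas \ref{line} and \ref{sum} give $c(i|I)>h-m/8$. This applies to at least $m/4$ indices $i\notin I$. Hence $\codim\Sigma\ge\frac m4(h-\frac m8)\ge m^2/16$, a contradiction.
\end{proof}

\section{Split members of a family of small codimension}

Write $g=h+m$ and, accordingly,
$$\tau=\begin{pmatrix}\tau'&b\\ {}^tb&\tau''\end{pmatrix},\qquad z=(z',z'').$$
For rational $h\times m$ matrices $\alpha,\beta$ we put
$$\HH_{\alpha,\beta}=\{\tau: b=\tau'\alpha+\beta\},\qquad \rho=\tau''-{}^t\alpha\tau'\alpha,\qquad \zeta=z''-{}^t\alpha z'.$$
The coordinates $(\tau',\rho)$ identify $\HH_{\alpha,\beta}$ with $\HH_h\times\HH_m$. Over this locus the equation $\zeta=0$ defines an abelian subvariety $B\subset A_\tau$. The coordinate $z'$ gives an isogeny $B\to A_{\tau'}$, and $A_\tau/B$ depends only on $\rho$. Dividing by a small enough product of arithmetic groups, we obtain a finite map $M'\times M''\to\cA_g$ from a product of Siegel modular varieties. Let $\cP\to M''$ be the variety parameterizing $s$ points and $r$ tangent vectors at the origin of $A_\tau/B$.

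Let $W$ be a smooth irreducible variety with a family $(A,\T)$ of ppav with symmetric theta divisors. Assume that $W\to\cA_g$ is quasi-finite, with image of codimension $c$. Suppose we are given:
\begin{itemize}
\item sections $y_1,\dots,y_s$ of $A$, linearly independent over $\ZZ$;
\item pointwise independent sections $v_1,\dots,v_r$ of $\Lie A$;
\item sections $\varepsilon_1,\dots,\varepsilon_k$ of $A[N]$, where $N$ is even and $k<h$.
\end{itemize}

\begin{prop}\label{split}
Assume that $c+(r+s)m<h-1$. Then there are $\alpha,\beta$ and an irreducible variety $W_1$, quasi-finite over $W$, on which $A$ is pulled back from $M'\times M''$, with the following properties.
\begin{enumerate}
\item The map $W_1\to\cP$ given by the images of the $y_j$ and $v_j$ is dominant. The image in $M'$ of its general fibre has codimension $c+(r+s)m$.
\item The $\varepsilon_a$ lie in $B$, the isogeny $B\to A_{\tau'}$ is injective on $B[N]$, and $\T$ is a translate of $\{\theta=0\}$ by a point of $B[2]$.
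\end{enumerate}
\end{prop}

We use the Ax--Schanuel theorem in the following form, see \cite[Theorem A]{BCFN} and also \cite{BT}.

\begin{thm}\label{AS}
Let $G$ be a connected algebraic group such that every proper Lie subalgebra lies in a proper algebraic one. Let $P\to W$ be a principal $G$-bundle with a flat algebraic connection whose Galois group is $G$. Let $Y$ be a component of the intersection of an irreducible subvariety $V\subset P$ with a horizontal leaf. If $\dim V<\dim Y+\dim G$, then the image of $Y$ lies in a subvariety of $W$ over which the Galois group is smaller than $G$.
\end{thm}

The condition on $G$ holds if its Lie algebra is perfect, because a Lie subalgebra contains the derived algebra of its algebraic hull.

\begin{proof}[Proof of Proposition \ref{split}]
\emph{Monodromy.} By Satake's classification \cite{Sa}, proper special subvarieties of $\cA_g$ have codimension at least $g-1$. So the image of $W$ is Hodge generic. We apply two results of Andr\'e \cite{An} to the $1$-motive $[\ZZ^s\to A]$ defined by the $y_j$. First, the connected algebraic monodromy group is normal in the derived generic Mumford--Tate group. Second, if $A$ has no constant part and the $y_j$ are independent over $\operatorname{End}A$, its unipotent radical is $H_1(A)^s$. Hence the algebraic monodromy group of $W$ is the perfect group
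$$G=\Sp(2g,\CC)\ltimes(\CC^{2g})^s .$$
The same holds for every positive-dimensional subvariety through a very general point of $W$. Indeed, its connected monodromy group is normal in $G$ and has non-trivial image in $\Sp(2g,\CC)$, so it equals $G$.

\smallskip
\emph{A submersion.} On a small open set of $W$, choose a symplectic basis of $H_1(A,\ZZ)$ and lifts of the $y_j$. Then $\tau$, $y_j$ and $v_j$ become holomorphic functions. Let $\Phi$ be the map given by the last $m$ rows of $\tau$ and the last $m$ coordinates of all the $y_j$ and $v_j$. Its target has dimension
$$e=hm+\tbinom{m+1}2+(r+s)m<\dim W.$$
We claim that $\Phi$ is generically a submersion.

Let $P$ be the $G$-bundle of frames of the de Rham realization of the $1$-motive. The Gauss--Manin connection is regular, so its Galois group is $G$. A frame determines a Lagrangian subspace $F\subset\CC^{2g}$, together with $s$ vectors and $r$ independent vectors in $\CC^{2g}/F$. This gives an algebraic equivariant map from $P$ to a homogeneous space of $G$, which on the leaf of our integral frame is $(\tau,y,v)$. So each fibre of $\Phi$ is cut out on that leaf by a subvariety of $P$ of codimension $e$. If the fibre through a very general point had codimension less than $e$, Theorem \ref{AS} would contradict the previous paragraph. The claim follows.

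\smallskip
\emph{Change of frame.} Fix $w\in W$ where $\Phi$ is a submersion. Let $E\subset(\Lie A_w)^\vee$ be the span of the last $m$ coordinates. Submersivity means two things: the map $X\mapsto d\tau(X)|_E$ has maximal rank, and on its kernel the restrictions of $dy_j(X)$ and $dv_j(X)$ to $E$ take arbitrary values.

Under a real symplectic change of frame, $d\tau$ transforms as a tensor. So do $dy_j$ and $dv_j$, up to vectors in the image of $d\tau(X)$, and for $X$ in that kernel these vectors are killed by $E$. Hence submersivity depends only on the pair $(w,E)$.

A unitary basis adapted to $E$ gives a real symplectic frame in which $\tau(w)=i\cdot 1_g$ and $E$ is spanned by the last $m$ coordinates. In this frame $\Phi$ is a submersion at a point where $b=0$. By the implicit function theorem, every nearby frame has such a point close to $w$.

\smallskip
\emph{A rational frame.} The $\varepsilon_a$ come from a symplectic direct summand of $H_1(A,\ZZ)$ of rank $2k$. Since $k<h$, its complement contains $m$ hyperbolic pairs of vectors on which the mod $2$ quadratic form of $\T$ vanishes. Take them as the last $m$ pairs of an integral symplectic basis $\mathfrak b$.

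By weak approximation there is a rational symplectic frame that is close to the real frame above, is integral at the primes dividing $N$, and is congruent to $\mathfrak b$ modulo $N$. In this frame $b=0$ defines a smooth germ of codimension $hm$ in $W$, along which the first $h$ pairs span the rational homology of an abelian subvariety $B$. The remaining components of $\Phi$ restrict to a submersion on this germ.

Let $L$ be the isotropic subspace spanned by the first vectors of the last $m$ pairs of the rational frame. Choose an integral symplectic basis congruent to $\mathfrak b$ modulo $2$ in which $L$ is spanned by the last $m$ unit vectors of $\ZZ^g$. This is possible because the integral stabilizer of that standard subspace surjects onto its stabilizer modulo $2$. Now $H_1(B,\QQ)$ is the graph of a rational map $L^\perp/L\to L$. In the new basis this says that $b=\tau'\alpha+\beta$ for rational $\alpha,\beta$.

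Let $W_1$ be the component of the fibre product of $W$ and $M'\times M''$ over $\cA_g$ that contains our germ. The submersion shows that $W_1\to\cP$ is dominant. Its general fibre has dimension $\dim W-e=\dim M'-c-(r+s)m$ and is quasi-finite over $M'$. This proves (1). The splitting is integral at the primes dividing $N$ and agrees modulo $N$ with the one given by $\mathfrak b$. This proves (2).
\end{proof}

\section{Degeneration of the locus $\cB_\mu$}

We now prove Theorem \ref{main}. Suppose that $\cB_\mu$ has a component of codimension less than $g-30\sqrt{\mu^3g}$. Then $g>900\mu^3$. We put
$$m=\lfloor8\sqrt{\mu g}\rfloor+1,\qquad h=g-m,$$
so that $8\mu\le m\le h$ and $m^2/16>4\mu g$.

\subsection{The family}
Over a generically finite cover of the component, choose a family of schemes $\fz$ as in the definition of $\cB_\mu$, supported on disjoint sections $x_1,\dots,x_k$. Translation and the formal logarithm turn the components of $\fz$ into subschemes of $\Lie A$. Together they span a subspace of dimension $r\le\mu$. Choosing a basis $v=(v_1,\dots,v_r)$ of it, we get subschemes $\fz_a\subset\CC^r$ supported at the origin, of lengths $d_a$.

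Each $\fz_a$ is determined by $r$ matrices of size $d_a$, so these subschemes depend on at most $\mu^3$ parameters in all. We fix general values of these parameters and shrink. This gives a smooth irreducible $W$, quasi-finite over $\cA_g$, on which the $\fz_a$ are constant. Its image has codimension $c<g-29\sqrt{\mu^3g}$. Since $m\le9\sqrt{\mu g}$, we have
\begin{equation}\label{room}
c+2\mu m<h-1 .
\end{equation}

Write $x_a=\sum_j n_{aj}y_j+\varepsilon_a$, where the sections $y_1,\dots,y_s$ are independent over $\ZZ$ and the $\varepsilon_a$ are torsion. Here $s\le k\le\mu$, so Proposition \ref{split} applies. After translating $\T$ and the $x_a$ by a point of $B[2]$, we may assume that $\T=\{\theta=0\}$.

The functionals on $\cO(\fz_a)$ are the operators $P(\p)|_0$, where $P$ runs over a translation invariant space $\Lambda_a$ of polynomials in $r$ variables. We fix a basis $p_{a\nu}$, $1\le\nu\le d_a$, of $\Lambda_a$.

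\subsection{A boundary point}
Let $Q$ be the matrix of the quadratic form
$$Q(n)=\sum n_i^2+\Bigl(\sum n_i\Bigr)^2$$
on $\ZZ^m$. For $i\ne j$, its minimum among the vectors with $n_in_j\ne0$ is $2$, attained only at $\pm(e_i-e_j)$.

We use the linear coordinates $(z',\zeta)$ on $\CC^g$, with $\alpha$ fixed by Proposition \ref{split}, but we now let $b$ vary freely. Let $\cU$ be the manifold with coordinates
$$t,\quad \tau',\ b,\ \tau_0,\quad (z_a',\zeta_a)_{1\le a\le k},\quad v',\ \xi .$$
Here $t$ is small, $\tau_0$ is a symmetric $m\times m$ matrix, $\xi$ is an $m\times r$ matrix, and $v'$ lies in the projective completion of the space of $h\times r$ matrices. A point with $t\ne0$ and $v'$ finite defines a tuple $(A_\tau,\T,x_a,v)$ by
$$\tau''=\frac{\log t}{\pi i}\,Q+\tau_0,\qquad x_a=(z_a',\zeta_a),\qquad v=(v',\xi).$$

The resulting map to the moduli stack of such tuples is a submersion with one-dimensional fibres. It is meromorphic on $\cU$ by the theory of toroidal compactification \cite{FC}. Concretely, theta functions with rational characteristics and their derivatives are convergent series in a root of $t$. So the closure $\widehat W\subset\cU$ of the set of points whose tuple occurs in $W$ is analytic, of pure dimension $\dim W+1$.

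For $n\in\ZZ^m$ we define the following functions on $\cU$:
$$\varphi_{a\nu}(n)=\exp(2\pi i\,{}^tn\zeta_a)\;p_{a\nu}(2\pi i\,{}^t\xi n).$$

\begin{lm}\label{point}
There is a point $p\in\widehat W$ with $t=0$ at which the following hold.
\begin{enumerate}
\item The abelian variety $A_{\tau'}$ is simple.
\item Any two of the $z_a'$ are either equal or distinct modulo the periods of $A_{\tau'}$.
\item Let $C$ be a class of indices $a$ with the same $z_a'$. Then all maximal minors of the matrix $\bigl(\varphi_{a\nu}(e_i)\bigr)$, with rows $1\le i\le m$ and columns $(a,\nu)$, $a\in C$, are nonzero.
\end{enumerate}
\end{lm}
\begin{proof}
Consider the arc in $\cP$ given by $\rho=\frac{\log t}{\pi i}Q+\rho_0$, along which the points have constant coordinates $\eta_1,\dots,\eta_s\in\CC^m$ and the tangent vectors have a constant matrix $\xi$. We take $(\rho_0,\eta,\xi)$ very general. The arc is meromorphic in a root of $t$.

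By Proposition \ref{split} and \eqref{room}, the fibres of $W_1$ over the arc give subvarieties of codimension less than $h-1$ in the Satake compactification of $M'$. Their limit at $t=0$ has the same codimension. The boundary has codimension $h$, and the non-simple locus is a countable union of subvarieties of codimension at least $h-1$. So the limit contains a simple interior point.

We obtain a sequence of points of $W_1$ along which $t\to0$ and $\tau'$ converges to the period matrix of a simple ppav. Then $b=\tau'\alpha+\beta$ and $\tau_0=\rho_0+{}^t\alpha\tau'\alpha$ converge too. As $\varepsilon_a\in B$, the point $x_a$ has a lift with $\zeta_a=\sum_j n_{aj}\eta_j$. Adding periods of $B$ makes $z_a'$ bounded. Along a subsequence the $z_a'$ and $v'$ converge, and this gives a point satisfying (1). To obtain (2), we change the lifts by periods in $\ZZ^g+\tau(\ZZ^h\oplus0)$. This alters the $\zeta_a$ by rational vectors.

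Within a class $C$ the vectors $(n_{aj})_j$ are distinct. Otherwise a nonzero point of $B[N]$ would map to zero in $A_{\tau'}$. Up to roots of unity, the entries of the $i$-th row of our matrix are
$$\exp\Bigl(2\pi \sqrt{-1}\sum_j n_{aj}\eta_{j,i}\Bigr)\,p_{a\nu}(2\pi \sqrt{-1}\,\xi_i),$$
where $\xi_i$ is the $i$-th row of $\xi$. These are linearly independent functions of the variables $\eta_{j,i}$ and $\xi_i$, and different rows involve different variables. So no maximal minor vanishes identically. There are only countably many possibilities for $C$ and for the roots of unity, so (3) holds for our very general choice.
\end{proof}

Let $T$ be a local irreducible component of $\widehat W\cap\{t=0\}$ at $p$. It is cut out by one equation, so
\begin{equation}\label{dimT}
\dim T=\dim W=\tbinom{g+1}2-c.
\end{equation}

\subsection{The limit of the heat equation}
The Fourier expansion of $\theta$ in the last $m$ variables is $\theta=\sum_{n\in\ZZ^m}\theta_n$, where
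\begin{align*}
\theta_n&=t^{Q(n)}\exp\bigl(\pi i\,{}^tn\tau_0n+2\pi i\,{}^tn\zeta\bigr)\,\vartheta_n(z'),\\
\vartheta_n(z')&=\exp\bigl(2\pi i\,{}^t(\alpha n)z'\bigr)\,\theta(\tau',z'+bn).
\end{align*}

Consider a point near $p$ whose tuple occurs in $W$. There is a nonzero invariant functional $\ell$ on $H^0(\cO_\fz(\T))$ that kills the image of $\kappa$. By \eqref{heat},
\begin{equation}\label{moments}
\sum_{n\in\ZZ^m} n_in_j\,\ell(\theta_n)=0\qquad\text{for all }i,j,
\end{equation}
where $\theta_n$ is evaluated at our lifts of the $x_a$.

These lifts are bounded and $t$ is small. So the lifts of two opposite points add up to a period in $\ZZ^g+\tau(\ZZ^h\oplus0)$. Under such periods $\theta_n$ transforms as $\theta$ does, and moreover $\theta_n(-z)=\theta_{-n}(z)$. Since $\ell$ is invariant, we get
\begin{equation}\label{even}
\ell(\theta_n)=\ell(\theta_{-n}).
\end{equation}

Write $\ell=\sum_aP_a(\p_v)|_{x_a}$ with $P_a\in\Lambda_a$. As $\Lambda_a$ is translation invariant, we can write
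$$P_a(\eta+\p_{v'})=\sum_\nu p_{a\nu}(\eta)\,D_{a\nu}\qquad(\eta\in\CC^r),$$
where the $D_{a\nu}$ are constant coefficient operators on $\CC^h$ of order less than $\mu$, not all zero. The tuple $D=(D_{a\nu})$ is a polynomial function of the $P_a$ and of $v'$. So its class $[D]$ lies in a fixed projective variety $\cD$ of dimension at most $\mu+rh\le\mu g$. With this notation,
\begin{equation}\label{terms}
\ell(\theta_n)=t^{Q(n)}\exp(\pi i\,{}^tn\tau_0n)\sum_{a,\nu}\varphi_{a\nu}(n)\,(D_{a\nu}\vartheta_n)(z_a').
\end{equation}

\begin{lm}\label{limit}
For every point of $T$ there is $[D]\in\cD$ such that
\begin{equation}\label{eqs}
\sum_{a,\nu}\varphi_{a\nu}(e_i-e_j)\,(D_{a\nu}\vartheta_{e_i-e_j})(z_a')=0\qquad\text{for all }i<j.
\end{equation}
\end{lm}
\begin{proof}
Approach the point by a sequence of points whose tuples occur in $W$. Scale $\ell$ so that $D$ has norm one, and pass to a subsequence along which $D$ converges. By \eqref{terms} we have $|\ell(\theta_n)|\le|t|^{Q(n)}K^{1+|n|^2}$ for a constant $K$. Divide \eqref{moments} by $t^2$ and let $t\to0$. Only the terms $n=\pm(e_i-e_j)$ survive, and they are equal by \eqref{even}.
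\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The equations \eqref{eqs} define an analytic subset of $T\times\cD$. It is proper over $T$, and surjects onto $T$ by Lemma \ref{limit}. So it has dimension at least $\dim T$ at some point $(p,[D])$.

Fix all the coordinates of this point except $b$. The fixed coordinates range over a space of dimension
$$\tbinom{g+1}2-hm+(k+r)g+\dim\cD .$$
By \eqref{dimT}, the solutions $b\in(\CC^h)^m$ of \eqref{eqs} have a component of codimension at most
$$c+(k+r)g+\dim\cD\le4\mu g<m^2/16 .$$

Let $b_i$ be the columns of $b$. The equations \eqref{eqs} have the form $F_{ij}(b_i-b_j)=0$. By Lemma \ref{point}(2), the function $F_{ij}$ is a theta combination unless the operator
$$\sum_{a\in C}\sum_\nu\varphi_{a\nu}(e_i-e_j)D_{a\nu}$$
vanishes for every class $C$. Choose $C$ on which $D$ is nonzero, and fix $j$. By translation invariance of the $\Lambda_a$, this operator equals $\sum\varphi_{a\nu}(e_i)D'_{a\nu}$ for a nonzero tuple $D'$ that does not depend on $i$. By Lemma \ref{point}(3) it vanishes for fewer than $\mu$ values of $i$. Since $A_{\tau'}$ is simple, Proposition \ref{differences} shows that the codimension is at least $m^2/16$. This is a contradiction.
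\end{proof}

\section{The equisingular strata}

By Theorem \ref{main}, we have $\codim\cB_\mu\ge g/20>\mu$ whenever $g\ge1000\mu^3$. We combine this with the following immediate consequence of the definition of $\cB_\mu$. Tangent spaces are taken in $\HH_g$.

\begin{lm}\label{count}
Let $A\notin\cB_\mu$ be a smooth point of a subvariety $Z$. Let $\fz\subset S$ be a symmetric subscheme of length at most $\mu$ on which $\kappa(T_AZ)$ vanishes. Then $\dim H^0(\cO_\fz(\T))^+\le\codim Z$.
\end{lm}

\begin{proof}[Proof of Theorem \ref{strata}]
Put $\mu=2\delta+2$ and let $Z$ be a component of $V$. Near a point of $V$, Siegel space maps to the product of the miniversal bases of the $f_i$, which has dimension $\delta$. The preimage of the origin lies in $V$. Hence $\codim Z\le\delta$, and a general $A\in Z$ lies outside $\cB_\mu$.

Let $\fz$ be the part of $S$ supported at the points $\pm x_i$. It has length $2\delta$, and $H^0(\cO_\fz(\T))^+$ has dimension $\delta$. Along $Z$ the jets of $\theta$ at $x_i$ stay in one contact orbit, so $\kappa(T_AZ)$ vanishes on $\fz$. Lemma \ref{count} gives $\codim Z=\delta$.

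Suppose that the general member of $Z$ has a further singular point $x$, which we may take to vary holomorphically along $Z$. Add $\pm x$ to $\fz$, or a length two scheme at $x$ if $x$ is an odd two-torsion point. By Section 1, $\kappa(T_AZ)$ vanishes on the enlarged scheme, which has $\delta+1$ independent invariant sections. This contradicts Lemma \ref{count}. Thus $S=\fz$, and $A$ is versal because $A\notin\cB_\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{versal}]
Put $\mu=(2c+1)^{c+2}$. Let $Z$ be any irreducible subvariety of codimension at most $c$, and let $A\in Z$ be general. Then $A\notin\cB_\mu$, so it suffices to show that $S$ has length at most $\mu$.

\smallskip
\emph{The number of singular points.} There is no singular odd two-torsion point. Otherwise Lemma \ref{count} would fail for its first order neighbourhood in $c+1$ directions. Applying the lemma to reduced schemes, we find that $S$ consists of at most $c$ orbits $\{\pm x\}$.

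\smallskip
\emph{The corank.} Fix a singular point $x$. As $A$ is general, $x$ extends to a family along $Z$ with constant corank $R$ and constant Milnor number. By the splitting lemma with parameters, the local equation of $\T$ along $Z$ is $f_\tau(u_1,\dots,u_R)$ plus a sum of squares, with $f_\tau\in\fm^3$. If $x$ is a two-torsion point we make the splitting equivariant. Then $\cO_{S,x}=\CC\{u\}/(f,\p f)$, and for $X\in T_AZ$ the germ of $\kappa(X)$ is the class of $\p_Xf\in\fm^3$.

Consider the functionals $\ell=\sum a_{ij}\p_{u_i}\p_{u_j}|_0$, with $(a_{ij})$ symmetric. It takes at most $R$ linear conditions for $\ell$ to descend to $\cO_{S,x}$. It then kills $\kappa(T_AZ)$, so at most $c$ more conditions make it kill the whole image of $\kappa$.

Symmetric matrices of rank at most two form a cone of dimension $2R-1$. If $R>c+1$, this cone contains a nonzero solution $\ell$. Such an $\ell$ factors through a subscheme of $S$ of length at most four, and it is invariant if $x$ is a two-torsion point. Symmetrizing, we get $A\in\cB_8\subset\cB_\mu$, which is false. Hence $R\le c+1$.

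\smallskip
\emph{The Milnor number.} Let $I$ be the integral closure of the Jacobian ideal of $f$. It contains $f$. In a family with constant Milnor number, the derivative with respect to the parameter is integral over the Jacobian ideal \cite[Theorem 1.1]{Gr}. So $\kappa(T_AZ)$ vanishes on the subscheme of $S$ defined by $I+\fm^{2c+1}$. Let $\fz$ be the union of this subscheme and its opposite. Its length is at most $2(2c+1)^R\le\mu$.

If $\fm^{2c}\not\subset I$, the associated graded ring of $\CC\{u\}/I$ is nonzero in each of the degrees $0,2,\dots,2c$. Then $\fz$ has at least $c+1$ independent invariant sections, contrary to Lemma \ref{count}. Therefore $\fm^{2c}\subset I$. The Milnor number of $f$ equals the multiplicity of $I$, so it is at most $(2c)^R$. Altogether $S$ has length at most $2c\,(2c)^{c+1}\le\mu$.
\end{proof}

\begin{thebibliography}{GMST}
\bibitem[An]{An} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).
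\bibitem[AM]{AM} A. Andreotti, A. Mayer, \emph{On period relations for abelian integrals on algebraic curves}, Ann. Scuola Norm. Sup. Pisa 21 (1967).
\bibitem[BT]{BT} B. Bakker, J. Tsimerman, \emph{Functional transcendence of periods and the geometric Andr\'e--Grothendieck period conjecture}, arXiv:2208.05182.
\bibitem[BCFN]{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag, J. Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.
\bibitem[CvdG]{CvdG} C. Ciliberto, G. van der Geer, \emph{Andreotti--Mayer loci and the Schottky problem}, Doc. Math. 13 (2008).
\bibitem[CP]{CP} E. Colombo, G. P. Pirola, \emph{Some density results for curves with non-simple Jacobians}, Math. Ann. 288 (1990).
\bibitem[De]{De} O. Debarre, \emph{Le lieu des vari\'et\'es ab\'eliennes dont le diviseur th\^eta est singulier a deux composantes}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).
\bibitem[ES]{ES} S. Eterovi\'c, T. Scanlon, \emph{Likely intersections}, preprint (2022).
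\bibitem[FC]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[FGSV]{FGSV} G. Farkas, S. Grushevsky, R. Salvati Manni, A. Verra, \emph{Singularities of theta divisors and the geometry of $\cA_5$}, arXiv:1112.6285.
\bibitem[Gr]{Gr} G.-M. Greuel, \emph{Constant Milnor number implies constant multiplicity for quasihomogeneous singularities}, Manuscripta Math. 56 (1986).
\bibitem[GLS]{GLS} G.-M. Greuel, C. Lossen, E. Shustin, \emph{Equisingular families of projective curves}, arXiv:math/0612310.
\bibitem[GMST]{GMST} S. Grushevsky, G. Mondello, R. Salvati Manni, J. Tsimerman, \emph{Compact subvarieties of the moduli space of complex abelian varieties}, preprint (2024).
\bibitem[GSM]{GSM} S. Grushevsky, R. Salvati Manni, \emph{Singularities of the theta divisor at points of order two}, arXiv:math/0701423.
\bibitem[KU]{KU} N. Khelifa, D. Urbanik, \emph{Existence and density of typical Hodge loci}, preprint (2023).
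\bibitem[Muk]{Muk} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981).
\bibitem[Mum]{Mum} D. Mumford, \emph{On the Kodaira dimension of the Siegel modular variety}, Lecture Notes in Math. 997, Springer, 1983.
\bibitem[Ran]{Ran} Z. Ran, \emph{On subvarieties of abelian varieties}, Invent. Math. 62 (1981).
\bibitem[Sa]{Sa} I. Satake, \emph{Holomorphic imbeddings of symmetric domains into a Siegel space}, Amer. J. Math. 87 (1965).
\bibitem[SV]{SV} R. Smith, R. Varley, \emph{Deformations of isolated even double points of corank one}, Proc. Amer. Math. Soc. 140 (2012).
\end{thebibliography}

\end{document}
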